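# Real zeros and super-positivity of $L$-functions of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any number field, more than $80\%$ of the quadratic Hecke $L$-functions are shown to have no zero in the sector $|\Im s|\le \Re s-\frac12$. The main new tool is a mollifier invariant under $s\mapsto 1-s$, which reduces the problem to the size of some Taylor coefficients. It follows that, for every $n$, the super-positivity predicted by Z. Yun and W. Zhang holds for infinitely many self-dual cuspidal representations of $GL(n)$. It also follows that there are number fields of arbitrarily large degree whose Dedekind zeta function has no zero in $(0,1)$. All results are unconditional.

**Contents.**
1. Introduction and statement of the results
2. A review of quadratic Hecke $L$-functions
3. Proof of Theorem A
4. The mollified moments near the critical point
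5. The twisted moments
6. Proofs of Theorems B and C

Appendix A. Zeros away from the critical point

Appendix B. The computation of a numerical series

## 1. Introduction and statement of the results

We begin by recalling the main theorem of [GH2].

**Theorem (D. Goldfeld–B. Huang (2018)).** *If $q$ is a large prime, then at least $12\%$ of the $L$-functions of primitive cusp forms of weight $2$ and level $q$ are super-positive.*

A self-dual $L$-function with completion $\Lambda(s)$ is *super-positive* if $\Lambda^{(j)}(\frac12)\ge0$ for every $j\ge0$. Z. Yun and W. Zhang [YZ, Appendix B] showed that the Riemann hypothesis implies this for every non-trivial self-dual cuspidal representation of $GL(n)$. Super-positivity rules out real zeros to the right of $\frac12$. By an argument of H. Stark and D. Zagier [SZ], it holds as soon as $\Lambda$ does not vanish on
$$\mathcal T:=\{s\in\mathbb C:\ |\Im s|\le \Re s-\tfrac12\}.$$

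As far as we know, the unconditional results available over number fields are the following.

- Super-positivity is known for infinite families on $GL(2)$ over $\mathbb Q$ [GH1, GH2]. Elsewhere it has been checked case by case; see [SV] for quadratic Dirichlet characters.
- J. B. Conrey and K. Soundararajan [CS] proved that at least $20\%$ of the functions $L(s,\chi_{-8d})$ have no zero in $[0,1]$. P. Gao [Ga] obtained the analogue over $\mathbb Q(i)$.
- The recent zero-free half-planes of [OA, Li] stay at a fixed distance from $\frac12$. They do not decide these questions, and we do not use them.

This leaves two problems open. Is there an infinite family of super-positive cuspidal $L$-functions of each degree $n$? Can every number field of large degree have a non-trivial real zero of its zeta function? Both are settled by the following theorem. Let $\mathcal F_K(X)$ be the set of quadratic Hecke characters of $K$ whose conductor has norm at most $X$. Its cardinality is asymptotic to a positive multiple of $X$.

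**Theorem A.** *Let $K$ be any number field. As $X\to\infty$,*
$$\#\{\chi\in\mathcal F_K(X):\ L(s,\chi)\ne0 \text{ on }\mathcal T\}\ \ge\ (0.805+o(1))\,\#\mathcal F_K(X).$$
*These characters satisfy $L(\sigma,\chi)>0$ for all $\sigma>0$ and $\Lambda^{(2j)}(\frac12,\chi)>0$ for all $j\ge0$. The same proportion is obtained if the local components of $\chi$ are prescribed at finitely many places.*

**Remark 1.1.** For $\mathbb Q$ and $\mathbb Q(i)$, this improves both the proportion and the zero-free region of [CS, Ga].

**Theorem B.** *Let $K_0$ be a number field and $n\ge1$. For large $X$, there are $\gg X$ self-dual cuspidal representations $\pi$ of $GL_n(\mathbb A_{K_0})$, with conductor of norm at most $X$, such that $\Lambda(s,\pi)$ has no zero in $\mathcal T$. Each of them is super-positive, and $\Lambda(\sigma,\pi)>0$ for all real $\sigma$.*

**Theorem C.** *Let $j\ge1$. For large $X$, there are $\gg_j X$ number fields $E$ of degree $2^j$ and absolute discriminant at most $X$ such that $\zeta_E$ has no zero in $\mathcal T$. In particular $\zeta_E<0$ on $(0,1)$. There is also an infinite tower of number fields with this property.*

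**Remark 1.2.** The representations in Theorem B are induced from Hecke characters. Theorem C extends to degree $2^jm$ whenever one field of degree $m$ has no zero in $\mathcal T$. The method does not produce fields of odd degree.

The works [CS, Ga, GH1, GH2] count zeros in boxes with Selberg's lemma. This forces the mollifier to coincide with $1/L$ on a long initial segment. We use instead a mollifier which is even in $z=\frac12(s-\frac12)\log X$ and has length $X^{\theta/2}$. Let $\Phi(z)$ be its product with the completed $L$-function, and let $\mathbb E$ denote the average over the family. Both are defined in Section 3. Put
$$F(z):=\frac{\cosh((1+\theta)z)-\cosh z}{z^2},\qquad F_0(z):=\frac{e^{(1+\theta)z}}{2z^2}.$$

**Proposition D.** *Fix $\frac12\le\theta<1$ and put $\mathcal L:=\frac12\log X$.*

*(i) As $X\to\infty$, uniformly on compact sets, $\mathbb E[\Phi(z)]\to F(z)$ and*
$$\mathbb E[\Phi(z)\Phi(z')]\to F(z)F(z')+\theta\int_0^1\frac{\sinh(zt)}{z}\,\frac{\sinh(z't)}{z'}\,dt.$$

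*(ii) There is $\delta>0$ such that, for $|\arg z|\le\pi/3$ and $10\le|z|\le\delta\mathcal L/2$,*
$$\mathbb E\big[|\Phi(z)/F_0(z)-1|^2\big]\ll e^{-|z|/5}+|z|/\mathcal L .$$

The mean of $\Phi$ has exponential type $1+\theta$, whereas its covariance has type $1$ in each variable. Comparing Taylor coefficients then shows that the mean dominates the fluctuation on the whole sector for most characters.

Proposition D rests on a twisted second moment over $K$. For this we follow the method that K. Soundararajan [So] developed over $\mathbb Q$, together with the large sieve of L. Goldmakher and B. Louvel [GL].

**Notations.** The letters $\varepsilon$ and $B$ denote an arbitrarily small and a sufficiently large constant, not always the same. Implied constants may depend on the fixed data $K,S,W,\theta,\delta$ and on $\varepsilon$, but $O(\delta)$ in an exponent has an absolute constant. The symbol $\square$ denotes a square, and $\sum^*$ is a sum over square-free elements.

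## 2. A review of quadratic Hecke $L$-functions

### 2.1. Quadratic symbols

We use a variant of the construction of B. Fisher and S. Friedberg [FF]. Let $S$ be a finite set of places of $K$ containing the infinite places, the places above $2$ and those of norm at most $100$. We take $S$ so large that the ring $R$ of $S$-integers is principal and has units of every signature.

Put $K_S:=\prod_{v\in S}K_v$. In $K_S^\times/K_S^{\times2}$, choose a complement $V$ to the image of $R^\times$, consisting of totally positive classes. For each non-zero prime ideal of $R$, fix a generator $p$ whose class lies in $V$. Let $\mathcal M$ be the monoid generated by these primes.

From now on $d,f,k,l,m,n,r$ denote elements of $\mathcal M$. We write $[m]\in V$ for the class of $m$, $|m|:=\#(R/mR)$, and $q:=|p|$. Let $\zeta_S(s):=\sum_m|m|^{-s}$, with residue $r_S$ at $1$.

Let $U\ni1$ represent $R^\times/R^{\times2}$, and let $\chi_a$ be the primitive character attached to $K(\sqrt a)/K$. Every character of order at most $2$ is uniquely of the form $\chi_{ud}$, with $u\in U$ and $d$ square-free, and $\chi_{ud}(m)=(\frac{ud}m)$. Its local components in $S$ depend only on $u$ and $[d]$.

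If $(\cdot,\cdot)_S$ is the product of the Hilbert symbols over $S$, the reciprocity law reads
$$\Big(\frac mn\Big)=(m,n)_S\Big(\frac nm\Big),\qquad \Big(\frac um\Big)=(u,m)_S. \tag{2.1}$$
The characters of $V$ are the Hecke characters of order at most $2$ unramified outside $S$. By class field theory they are exactly the maps $[m]\mapsto(\frac um)$ with $u\in U$, each occurring once.

### 2.2. The functional equation

Let $L^S$ denote the Euler product over places outside $S$. For square-free $d$ with $[d]=\kappa$, the completed $L$-function has the form
$$\Lambda(s,\chi_{ud})=|d|^{(s-1/2)/2}\,\Gamma_{u,\kappa}(s)L^S(s,\chi_{ud})=\Lambda(1-s,\chi_{ud}). \tag{2.2}$$
Here $\Gamma_{u,\kappa}$ is the product of the local factors in $S$ and an exponential. It is holomorphic and non-zero for $\Re s>0$. The quotient $\Gamma_{u,\kappa}(1-s)/\Gamma_{u,\kappa}(s)$ is holomorphic for $\Re s<1$, with polynomial growth in closed vertical strips there.

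### 2.3. The large sieve

The characters $\chi_d$ have trivial infinite type and satisfy (2.1). If $d,d'$ are coprime and square-free with $[d]=[d']$, then $\chi_d\chi_{d'}$ has conductor exactly $dd'$. So they form a quadratic Hecke family in the sense of [GL]. Theorem 1.1 of that paper, which extends [HB], gives
$$\sum_{|d|\le D}^{*}\Big|\sum_{|n|\le N}^{*}a_n\Big(\frac dn\Big)\Big|^2\ll(DN)^\varepsilon(D+N)\sum_n|a_n|^2$$
for arbitrary complex numbers $a_n$.

**Lemma 2.1.** *If $|a_n|\le1$, $u\in U$ and $\frac12\le\Re s\le\frac34$, then*
$$\sum_{|d|\le D}^{*}\Big|\sum_{|n|\le N}a_n\Big(\frac{d}n\Big)\Big|^2\ll(DN)^\varepsilon(D+N)N, \tag{2.3}$$
$$\sum_{|d|\le D}^{*}|L^S(s,\chi_{ud})|^4\ll D^{1+\varepsilon}(1+|s|)^B. \tag{2.4}$$

**Proof of Lemma 2.1.** For (2.3), write $n=n_0n_1^2$ with $n_0$ square-free. Apply Minkowski's inequality in $n_1$ and the large sieve in $n_0$.

For (2.4), restrict $d$ to a dyadic range and a class in $V$. Use the approximate functional equation [IK, Theorem 5.3], and separate $d$ from $n$ by Mellin inversion. The squares of the resulting Dirichlet polynomials have length $\ll D^{1+\varepsilon}(1+|s|)^B$ and coefficients $\ll D^\varepsilon(1+|s|)^B|n|^{-1/2}$. Now apply (2.3) to dyadic blocks. ∎

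### 2.4. The criterion of Stark and Zagier

**Lemma 2.2** ([SZ], [GH1]). *Let $\Lambda(s)=\Lambda(1-s)$ be entire of order $1$, positive for large real $s$, and with infinitely many zeros, none of them in $\mathcal T$. Then $\Lambda^{(2j)}(\frac12)>0$ for all $j\ge0$. In particular $\Lambda>0$ on $\mathbb R$.*

**Proof of Lemma 2.2.** We have $\Lambda(\frac12)>0$ and $\Lambda(\frac12+z)=\Lambda(\frac12)\prod(1-z^2/\rho^2)$, the product being over pairs $\pm\rho$ of zeros. By hypothesis $\Re\rho^2<0$. If $\rho^2$ is real, its factor is $1+z^2/|\rho|^2$. Otherwise two conjugate factors multiply to $1-2\Re(\rho^{-2})z^2+|\rho|^{-4}z^4$. All these polynomials in $z^2$ have positive coefficients. ∎

## 3. Proof of Theorem A

### 3.1. Principle of the proof

Fix $u\in U$ and $\kappa\in V$, and let $\mathcal D$ be the set of square-free $d$ with $[d]=\kappa$. The conductor of $\chi_{ud}$ has norm a fixed multiple of $|d|$. Let $W\ge0$ be smooth, compactly supported in $(0,\infty)$ and not identically zero, with Mellin transform $\widetilde W$. Define
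$$\mathbb E[\phi]:=\frac1{\rho_S\widetilde W(1)X}\sum_{d\in\mathcal D}W\Big(\frac{|d|}X\Big)\phi(d),\qquad \rho_S:=\frac{r_S}{\#V\,\zeta_S(2)},$$
and write $\mathbb P$ for the average of an indicator function. We shall see in Section 5.2 that $\mathbb E[1]=1+O(X^{-1/4})$.

It suffices to prove that
$$\limsup_{X\to\infty}\ \mathbb P\big(L(s,\chi_{ud})\text{ has a zero in }\mathcal T\big)\le0.195. \tag{3.1}$$
Indeed, we may let $W$ approximate the indicator of $[1,2]$, sum over dyadic ranges, and sum over the finitely many pairs $(u,\kappa)$. Local conditions select some of these pairs, once $S$ has been enlarged. The positivity statements follow from Lemma 2.2.

### 3.2. Choosing the mollifier

For any $d$ with $[d]=\kappa$, put $\psi_d(m):=(\frac{ud}m)$ and $L(s,d):=\sum_m\psi_d(m)|m|^{-s}$. Set
$$\lambda(\alpha,d):=|d|^{\alpha/2}\gamma(\alpha)L(\tfrac12+\alpha,d),\qquad \gamma(\alpha):=\Gamma_{u,\kappa}(\tfrac12+\alpha)/\Gamma_{u,\kappa}(\tfrac12).$$
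For $d\in\mathcal D$ with $d\ne1$, this is an even entire function of $\alpha$. Our mollifier is
$$M(z,d):=\sum_m\frac{\mu(m)\psi_d(m)}{|m|^{1/2}}P_z\Big(\frac{\log|m|}{\mathcal L}\Big),\qquad P_z(x):=\frac{\cosh((\theta-x)z)-1}{z^2}\,\mathbf 1_{x\le\theta}.$$
We put $\Phi(z)=\Phi(z,d):=\lambda(z/\mathcal L,d)M(z,d)$. This function is entire, even, and real on $\mathbb R$. Hence
$$\Phi(z,d)=F(z)+\sum_{j\ge0}\xi_j(d)z^{2j},\qquad \xi_j(d)\in\mathbb R.$$
Taking Taylor coefficients in Proposition D(i), we get
$$\mathbb E[\xi_j^2]\to\frac{\theta}{(4j+3)\,(2j+1)!^2}. \tag{3.2}$$

A zero of $L(s,\chi_{ud})$ in $\mathcal T$ gives a zero $z=\mathcal L(s-\frac12)$ of $\Phi$ in the sector $\mathcal C:=\{|\Im z|\le\Re z\}$. The following elementary lemma is proved in Appendix B.

**Lemma 3.1.** *There are $\theta\in[\frac12,1)$ and positive numbers $w_j$ such that, for $z\in\mathcal C$,*
$$|F(z)|\ge\tfrac12,\qquad |F(z)|^2\ge\sum_{j\ge0}w_j|z|^{4j},$$
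*and such that*
$$\sum_{j\ge0}\frac{\theta}{w_j(4j+3)\,(2j+1)!^2}<0.195.$$

We fix this $\theta$.

### 3.3. The successive steps

Let $A\ge20$ and $0<\eta\le\delta/6$. We divide $\mathcal C$ into three ranges.

**The range $|z|\le A$.** For an integer $J$, put
$$Q_J:=\sum_{j\le J}\frac{\xi_j^2}{w_j},\qquad R_J:=\sum_{j>J}|\xi_j|A^{2j}.$$
By the Cauchy–Schwarz inequality and Lemma 3.1, throughout this range
$$|\Phi(z)-F(z)|\le Q_J^{1/2}|F(z)|+R_J.$$
So a zero forces $Q_J\ge(1-\varepsilon)^2$ or $R_J\ge\varepsilon/2$.

By (3.2), $\lim\mathbb E[Q_J]<0.195$. Cauchy's formula on $|z|=2A$ and Proposition D(i) give $\mathbb E[\xi_j^2]\ll_A(2A)^{-4j}$ uniformly in $j$, whence $\mathbb E[R_J]\ll_A4^{-J}$. Apply Markov's inequality, then let $X\to\infty$, $J\to\infty$ and $\varepsilon\to0$ in that order. The upper limit of the probability of a zero in this range is at most $0.195$.

**The range $A\le|z|\le\eta\mathcal L$.** Let $\varrho=2^iA\le\eta\mathcal L$ with $i\ge0$. Suppose that $\Phi$ vanishes at a point of $\mathcal C$ with $\varrho\le|z|\le2\varrho$. Subharmonicity on the disc of radius $\varrho/5$ about that point gives
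$$1\ll\varrho^{-2}\iint|\Phi(z)/F_0(z)-1|^2\,dx\,dy,$$
the integral being over $|\arg z|\le\pi/3$, $\varrho/2\le|z|\le3\varrho$. By Proposition D(ii), this event has probability $\ll e^{-\varrho/10}+\varrho/\mathcal L$. The sum over $i$ is $\ll e^{-A/10}+\eta$.

**The range $|z|\ge\eta\mathcal L$.** A zero of the $L$-function in this range satisfies $\Re s\ge\frac12+\frac\eta2$ and $|\Im s|\le\frac12$. By Lemma A.1, this has probability $o(1)$.

### 3.4. End of the proof

The left-hand side of (3.1) is at most $0.195+O(e^{-A/10}+\eta)$, with a constant independent of $A$ and $\eta$. Let $A\to\infty$ and $\eta\to0$. ∎

## 4. The mollified moments near the critical point

### 4.1. Statement of the twisted moments

Put $\omega(m):=\prod_{p\mid m}(1+q^{-1})^{-1}$ if $m=\square$, and $\omega(m):=0$ otherwise. For $j\in\{1,2\}$ and $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_j)$ with $\Re\alpha_i>0$, define
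$$D(\boldsymbol\alpha;l):=\sum_{n_1,\dots,n_j}\frac{\omega(ln_1\cdots n_j)}{|l|^{1/2}\prod_i|n_i|^{1/2+\alpha_i}}=D^*(\boldsymbol\alpha;l)\prod_{i\le i'}\zeta_S(1+\alpha_i+\alpha_{i'}).$$

Suppose that $\Re\alpha_i\ge-\sigma$ with $0\le\sigma<\frac14$. The Euler factors of $D^*$ at $p\nmid l$ are $1+O(q^{-2+4\sigma})$. So $D^*$ is holomorphic for $\Re\alpha_i>-\frac14$. Writing $l=l_0l_1^2$ with $l_0$ square-free, the remaining factors give
$$D^*(\boldsymbol\alpha;l)\ll|l|^\varepsilon|l_0|^{-1+\sigma}|l_1|^{-1},\qquad \sum_{|l|\le N}|D^*(\boldsymbol\alpha;l)|\ll N^{\sigma+\varepsilon}. \tag{4.1}$$
Finally set
$$h(\boldsymbol\alpha):=\frac{\widetilde W(1+\frac12\sum\alpha_i)}{\widetilde W(1)}\prod_i\gamma(\alpha_i),\qquad T(\boldsymbol\alpha;l):=X^{\frac12\sum\alpha_i}h(\boldsymbol\alpha)D(\boldsymbol\alpha;l).$$

**Proposition 4.1.** *Let $\nu:=(1-\theta)/20$. There is $0<\delta\le\nu/100$ such that the following holds for $j=1,2$ and $|\alpha_i|\le\delta$. If $\mathcal B(d)=\sum_l b_l\psi_d(l)|l|^{-1/2}$, with $|b_l|\le1$ supported on $|l|\le X^{j\theta/2}$, then*
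$$\mathbb E\Big[\mathcal B\prod_{i\le j}\lambda(\alpha_i)\Big]=\sum_lb_l\sum_{\pm}T(\pm\alpha_1,\dots,\pm\alpha_j;l)+O(X^{-\nu}),$$
*where the inner sum is over all $2^j$ choices of signs.*

The simple poles of $T$ along $\alpha_i=0$ and $\alpha_1=\pm\alpha_2$ cancel in pairs in the sum over signs, because $T$ is symmetric. The main term is therefore holomorphic. The proposition is proved in Section 5.

### 4.2. An integral formula

We evaluate the mollified moments through Euler products of ratios, in the manner of [CSn]. For $|z|\le\delta\mathcal L$ and $x\ge0$ we have $P_z(x)\ll X^{\delta/2}$ and
$$P_z(x)=\frac1{2\pi i}\int_{\Re c>|\Re z|}\frac{e^{c(\theta-x)}}{c(c^2-z^2)}\,dc.$$
Let $|z|,|z'|\le\delta\mathcal L$ with $zz'(z^2-z'^2)\ne0$. Proposition 4.1 gives, with an error $O(X^{-\nu/2})$,
$$\mathbb E[\Phi(z)\Phi(z')]=\sum_{\substack{a=\pm z\\ b=\pm z'}}\frac{e^{a+b}h(a/\mathcal L,b/\mathcal L)}{(2\pi i)^2}\iint\frac{e^{\theta(c+c')}\,\mathcal Z\mathcal A\ dc\,dc'}{cc'(c^2-a^2)(c'^2-b^2)}. \tag{4.2}$$
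The lines lie to the right of $|\Re z|$ and $|\Re z'|$, so that (4.1) justifies the interchange of sums and integrals. With $\tilde\zeta(x):=\zeta_S(1+x/\mathcal L)/(r_S\mathcal L)$, we have set
$$\mathcal Z:=\frac{\tilde\zeta(2a)\tilde\zeta(2b)\tilde\zeta(a+b)\tilde\zeta(c+c')}{\tilde\zeta(a+c)\tilde\zeta(a+c')\tilde\zeta(b+c)\tilde\zeta(b+c')}.$$

The Euler factor of $\mathcal Z\mathcal A$ at $p$ is the mean value of
$$\frac{(1-yq^{-1/2-c/\mathcal L})(1-yq^{-1/2-c'/\mathcal L})}{(1-yq^{-1/2-a/\mathcal L})(1-yq^{-1/2-b/\mathcal L})},$$
where $y=0$ with probability $1/(q+1)$, and $y=\pm1$ with equal probabilities otherwise. Expanding this shows that $\mathcal A$ is a bounded holomorphic function of $(a,b,c,c')/\mathcal L$ when these four variables have real part at least $-\frac18$. Moreover, $\mathcal Z=\mathcal A=1$ when $(c,c')=(a,b)$. In particular $\mathcal A=1$ at the origin.

The classical bounds for $\zeta_K^{\pm1}$ on $\Re s\ge1$ give, for $\Re x\ge0$,
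$$\tilde\zeta(x)\ll|x|^{-1}(1+|x|/\mathcal L)^{5/4},\qquad \tilde\zeta(x)^{-1}\ll|x|(1+|x|/\mathcal L)^{-3/4}.$$
Also $\tilde\zeta(x)\ll|x|^{-1}$ for $|x|\le\mathcal L/2$. Hence, on all contours used below,
$$\mathcal Z\ll|\mathcal Z_\infty|,\qquad \mathcal Z_\infty:=\frac{(a+c)(a+c')(b+c)(b+c')}{4ab(a+b)(c+c')}. \tag{4.3}$$
For fixed $a,b$, the integrand in (4.2) is thus $\ll|cc'(c+c')|^{-1}$, which is integrable.

In the same way, with an error $O(X^{-\nu/2})$,
$$\mathbb E[\Phi(z)]=\sum_{a=\pm z}\frac{e^ah(a/\mathcal L)}{2\pi i}\int\frac{e^{\theta c}}{c(c^2-a^2)}\,\frac{\tilde\zeta(2a)}{\tilde\zeta(a+c)}\,\mathcal A_1\,dc, \tag{4.4}$$
where $\mathcal A_1$ is bounded and holomorphic in the same region and equals $1$ at $c=a$.

### 4.3. Proof of Proposition D(i)

By the maximum principle, it suffices to prove uniform convergence for $|z|=\varrho$, $|z'|=2\varrho$, with $\varrho$ fixed. There, dominated convergence allows us to replace $\tilde\zeta(x)$ by $1/x$, and $h,\mathcal A,\mathcal A_1$ by $1$. Then (4.4) tends to
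$$\sum_{a=\pm z}\frac{e^a}{2a}\cdot\frac1{2\pi i}\int\frac{e^{\theta c}\,dc}{c(c-a)}=\sum_{a=\pm z}\frac{e^a(e^{\theta a}-1)}{2a^2}=F(z).$$

For (4.2), the identity $(a+c')(b+c)=(c-a)(c'-b)+(a+b)(c+c')$ gives
$$\frac{\mathcal Z_\infty}{(c^2-a^2)(c'^2-b^2)}=\frac1{4ab}\Big(\frac1{(c-a)(c'-b)}+\frac1{(a+b)(c+c')}\Big).$$
The first term contributes $F(z)F(z')$. In the second, write $(c+c')^{-1}=\int_0^\infty e^{-(c+c')x}dx$. It then contributes
$$\theta\sum_{a,b}\frac{e^{a+b}}{4ab(a+b)}=\frac\theta{2zz'}\Big(\frac{\sinh(z+z')}{z+z'}-\frac{\sinh(z-z')}{z-z'}\Big)=\theta\int_0^1\frac{\sinh(zt)\sinh(z't)}{zz'}\,dt.\qquad∎$$

### 4.4. Proof of Proposition D(ii)

Suppose first that $|z'-\bar z|\le3$ and $|z'-z|\ge1$. Take $\Re c=\Re c'=\Re z+4$ in (4.2). If $a=-z$ or $b=-z'$, then $e^{a+b}\ll1$, and (4.3) bounds the term by $|z|^Be^{2\theta\Re z}$.

For $(a,b)=(z,z')$, move both lines to real part $1$. Only the poles $c=z$ and $c'=z'$ are crossed. The double residue is $F_0(z)F_0(z')h(z/\mathcal L,z'/\mathcal L)$. By (4.3), the three other terms are $\ll|z|^Be^{(2+\theta)\Re z}$. Since $\theta\Re z\ge|z|/4$, we obtain
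$$\frac{\mathbb E[\Phi(z)\Phi(z')]}{F_0(z)F_0(z')}=1+O\big(e^{-|z|/5}+|z|/\mathcal L\big).$$

One of the circles $|z'-\bar z|=1$ and $|z'-\bar z|=3$ stays at distance at least $1$ from $z$. So the estimate holds at $z'=\bar z$ by the maximum principle. The same contour shift in (4.4) gives the same estimate for $\mathbb E[\Phi(z)]/F_0(z)$. It remains to expand the square. ∎

## 5. The twisted moments

We now prove Proposition 4.1, after two lemmas.

### 5.1. The dual sums

Following [So], let $G_k(m)$ be multiplicative in $m$ and given, for $p^h\,\|\,k$ and $j\ge1$, by
$$G_k(p^j):=\begin{cases}q^j-q^{j-1}&\text{if } j\le h,\ j\text{ even},\\ -q^h&\text{if } j=h+1,\ j\text{ even},\\ \big(\frac{k/p^h}p\big)q^{h+1/2}&\text{if } j=h+1,\ j\text{ odd},\\ 0&\text{otherwise.}\end{cases}$$
The next lemma takes the place of Poisson summation. Over $\mathbb Q$, a functional equation of this kind was used by M. Čech [Ce].

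**Lemma 5.1.** *The series $\Xi(w,m):=\sum_{[d]=\kappa}\psi_d(m)|d|^{-w}$ continues to an entire function unless $m=\square$. In that case its only pole is simple, at $w=1$, with residue $(r_S/\#V)\prod_{p\mid m}(1-q^{-1})$. For $\Re w<0$,*
$$\Xi(w,m)=|m|^{-w}\sum_{v\in U}\sum_kc_{v,[k]}(w)\Big(\frac vm\Big)G_k(m)|k|^{w-1}.$$
*The finitely many functions $c_{v,[k]}$ do not depend on $m$. They are holomorphic for $\Re w<1$, with polynomial growth in closed vertical strips.*

**Proof of Lemma 5.1.** By (2.1) and orthogonality on $V$,
$$\Xi(w,m)=\frac{(u\kappa,m)_S}{\#V}\sum_{u'\in U}(u',\kappa)_S\sum_d\Big(\frac{u'm}d\Big)|d|^{-w}. \tag{5.1}$$
This gives the continuation and the pole. We claim that, for $\Re w<0$, the inner series equals
$$\frac{\Gamma_{u',[m]}(1-w)}{\Gamma_{u',[m]}(w)}\,|m|^{-w}\sum_k\Big(\frac{u'}k\Big)(k,m)_S\,G_k(m)|k|^{w-1}. \tag{5.2}$$

Let $m_0$ be the square-free part of $m$, and put $\chi:=\chi_{u'm_0}$. If $G_k(m)\ne0$, then each prime of $m_0$ divides $k$ to an even power. By (2.1), the symbols in (5.2), including those in $G_k(m)$, therefore multiply to $\chi(k')$, where $k'$ is the part of $k$ prime to $m_0$.

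So $|m|^{-w}\sum_k$ is an Euler product. Its factor at $p^j\,\|\,m$ is $(1-\chi(p)q^{w-1})^{-1}$ if $j=0$, and $q^{1/2-w}$ if $j$ is odd. If $j\ge2$ is even, it is
$$-\chi(p)q^{-w}+\frac{1-q^{-1}}{1-\chi(p)q^{w-1}}=\frac{1-\chi(p)q^{-w}}{1-\chi(p)q^{w-1}}.$$
The product is $|m_0|^{1/2-w}L^S(1-w,\chi)\prod_{p\mid m}(1-\chi(p)q^{-w})$, and the claim follows from (2.2). Finally, expand the dependence on $[m]$ in (5.1) and (5.2) in characters of $V$. ∎

Put $\tau_{x,y}(n):=\sum_{n_1n_2=n}|n_1|^{-x}|n_2|^{-y}$. Given $f\in\mathcal M$, $v\in U$ and $(l,f)=1$, define
$$Z_{k,l}(x,y):=\sum_{(n,f)=1}\tau_{x,y}(n)\Big(\frac v{nl}\Big)\frac{G_k(nl)}{|nl|^{1/2}}.$$
The Euler factor at $p\nmid fkl$ is $1+(\frac{vk}p)t_p$, where $t_p:=q^{-x}+q^{-y}$. At the other primes we use $|G_k(p^j)|\le q^{j/2+\min(j,h)/2}$. This gives
$$Z_{k,l}(x,y)=L^S(x,\chi_{vk})L^S(y,\chi_{vk})Z^*_{k,l}(x,y),\qquad Z^*_{k,l}\ll|fkl|^\varepsilon|\gcd(k,l)|^{1/2}, \tag{5.3}$$
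with $Z^*_{k,l}$ holomorphic, for $\Re x,\Re y\ge\frac12+\delta$.

**Lemma 5.2.** *If $\frac12+\delta\le\Re x,\Re y\le\frac34$ and $|b_l|\le1$, then*
$$\sum_{|k|\le Q}\Big|\sum_{\substack{|l|\le N\\(l,f)=1}}b_lZ_{k,l}(x,y)\Big|\ll(|f|QN)^\varepsilon(1+|x|+|y|)^BN^{1/2}\big(Q+(QN)^{1/2}\big).$$

**Proof of Lemma 5.2.** We omit the first two factors on the right throughout. Write $l=l'l''$ with $l'\mid k^\infty$ and $(l'',k)=1$. Since $q>100$, we have $|t_p|\le\frac15$, and a comparison of Euler factors gives
$$Z_{k,l}=Z_{k,l'}\,\mu^2(l'')\prod_{p\mid l''}\frac{(\frac{vk}p)-t_p}{1-t_p^2}.$$
Expand the product by writing $l''=rn$, where $r$ collects the primes at which $-t_p$ is chosen. Write also $k=k_0k_1^2$ with $k_0$ square-free, and put $Q_0:=Q/|k_1|^2$. By (5.3), our sum is
$$\ll\sum_{k_1}\sum_{|r|\le N}|r|^{-1/2}\sum_{|k_0|\le Q_0}^{*}\ \sum_{\substack{l'\mid k^\infty\\ |l'|\le N}}|L^S(x,\chi_{vk_0})L^S(y,\chi_{vk_0})|\,|l'|^{1/2}\Big|\sum_{|n|\le N/|l'r|}a_n\Big(\frac{k_0}n\Big)\Big|,$$
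where the coefficients $a_n\ll N^\varepsilon$ do not depend on $k_0$.

Apply the Cauchy–Schwarz inequality in $(k_0,l')$. Each $k$ admits $O((QN)^\varepsilon)$ values of $l'$, so the factor containing the $L$-functions is $\ll Q_0^{1/2}$ by (2.4).

In the other factor, $k_0$ is a multiple of $m(l')$, the product of the primes dividing $l'$ but not $k_1$. Rankin's trick gives $\sum_{|l'|\le N}|m(l')|^{-1}\ll(QN)^\varepsilon$. By (2.3), the square of this factor is
$$\ll\sum_{|l'|\le N}\Big(\frac{Q_0}{|m(l')|}+\frac N{|l'|}\Big)\frac N{|r|}\ll\frac{N(Q_0+N)}{|r|}.$$
We are left with $N^{1/2}\sum_{k_1,r}|r|^{-1}(Q_0+(Q_0N)^{1/2})$, which is of the stated size. ∎

### 5.2. The first moment

By the maximum principle we may assume that $\alpha:=\alpha_1$ and $\beta:=\alpha_2$ satisfy $|\alpha|=\delta$ and $|\beta|=2\delta$. When $j=1$, take any such $\beta$. By a dyadic decomposition we may assume that $b_l$ is supported on $N/2<|l|\le N$.

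As in [Yo], we use a weight which cancels unwanted poles:
$$H(s):=e^{s^2}\prod_{\xi}\Big(1-\frac{s^2}{\xi^2}\Big),\qquad \xi\in\Big\{\alpha,\ \beta,\ \frac{\alpha+\beta}2,\ \frac12\pm\alpha,\ \frac12\pm\beta\Big\}.$$
Put
$$I(\boldsymbol\alpha;d):=\frac1{2\pi i}\int_{(2)}\prod_i\lambda(\alpha_i+s,d)\,H(s)\frac{ds}s.$$
For $d\in\mathcal D$ with $d\neq1$, the functional equation gives $\prod_i\lambda(\alpha_i,d)=I(\boldsymbol\alpha;d)+I(-\boldsymbol\alpha;d)$.

Let $j=1$. We have
$$\sum_{d\in\mathcal D}\psi_d(m)|d|^{-w}=\frac{\Xi(w,m)}{\zeta_S(2w)}\prod_{p\mid m}(1-q^{-2w})^{-1},$$
with residue $\rho_S\,\omega(m)$ at $w=1$. The case $m=1$ gives $\mathbb E[1]=1+O(X^{-1/4})$.

In $\mathbb E[\mathcal B\,I(\alpha)]$, move $s$ to $\Re s=\frac12+4\delta$ and expand the $L$-function. Insert the Mellin inversion formula for $W$, and move $w$ to $\Re w=\frac12+\delta$. On that line, (5.1) and (2.4) give $\sum_{|m|\le Q}|\Xi(w,m)|\ll Q^{1+\varepsilon}(1+|w|)^B$. So the new integral contributes $\ll X^{-1/4+O(\delta)}N^{1/2}$.

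The residue at $w=1$ contributes
$$\frac1{2\pi i}\int\sum_lb_lT(\alpha+s;l)H(s)\frac{ds}s=\sum_lb_lT(\alpha;l)+O\big(X^{-1/10+O(\delta)}N^{1/5}\big),$$
on moving to $\Re s=-\frac15$ and using (4.1). As $N\le X^{\theta/2}$, both errors are acceptable for small $\delta$.

### 5.3. The second moment

Let $j=2$, so that $N\le X^\theta$. Put $Y:=X^{(1-\theta)/8}$. We evaluate
$$\Sigma:=\sum_{[d]=\kappa}\mu^2(d)W(|d|/X)\mathcal B(d)I(\alpha,\beta;d),$$
using $\mu^2(d)=\sum_{f^2\mid d}\mu(f)$.

**Treatment of the terms $|f|>Y$.** Here $d=d_0d_1^2$, with $d_0$ square-free and $|d_1|>Y$. Move the line in $I$ to $\Re s=3\delta$. If $ud$ is a square, the poles met are cancelled by $H$. Hölder's inequality in $d_0$ and Lemma 2.1 bound these terms by
$$X^{O(\delta)}\sum_{Y<|d_1|\ll\sqrt X}\Big(\frac X{|d_1|^2}\Big)^{1/2}\Big(\frac X{|d_1|^2}+N\Big)^{1/2}\ll X^{O(\delta)}\Big(\frac XY+(XN)^{1/2}\Big).$$

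For $|f|\le Y$, put $a:=\alpha+s$ and $b:=\beta+s$. The term indexed by $f$ is
$$\frac{\mu(f)}{(2\pi i)^2}\int_{(2)}\int_{(2)}\frac{H(s)}s\gamma(a)\gamma(b)\widetilde W\Big(w+\frac{a+b}2\Big)\frac{X^{w+\frac{a+b}2}}{|f|^{2w}}\sum_{(nl,f)=1}\frac{b_l\tau_{a,b}(n)}{|nl|^{1/2}}\,\Xi(w,nl)\,dw\,ds.$$
Move $w$ to $\Re w=-\delta$, crossing $w=1$. By Lemma 5.1, the inner sum on the new line is the absolutely convergent series
$$\sum_{v\in U}\sum_kc_{v,[k]}(w)|k|^{w-1}\sum_{(l,f)=1}b_l|l|^{-w}Z_{k,l}(a+w,b+w). \tag{5.4}$$
For each $k$, move $s$ to $\Re s=\frac12+4\delta$. By (5.3), poles occur only when $v=1$ and $k=\square$, at $a+w=1$ and at $b+w=1$. There are thus three kinds of terms left.

**Treatment of the residue at $w=1$.** Move $s$ to $\Re s=3\delta$ and extend the sum to all $f$, at a cost of $X^{1+O(\delta)}/Y$. For $m=\square$,
$$\frac{r_S}{\#V}\prod_{p\mid m}(1-q^{-1})\sum_{(f,m)=1}\frac{\mu(f)}{|f|^2}=\rho_S\,\omega(m).$$
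Now move $s$ to $\Re s=-\frac15$. The poles of the three zeta factors are cancelled by $H$. By (4.1), we obtain
$$\rho_S\widetilde W(1)X\sum_lb_lT(\alpha,\beta;l)+O\big(X^{4/5+O(\delta)}N^{1/5}\big).$$

**Treatment of the remaining double integrals.** Split $k$ into dyadic ranges $|k|\asymp Q$. If $Q\ge N$, keep $\Re w=-\delta$. If $Q<N$, move to $\Re w=\frac12$ and $\Re s=3\delta$ while keeping $s+w$ fixed; no pole is crossed. By Lemma 5.2, each range contributes
$$\ll X^{1/2+O(\delta)}Q^\varepsilon N^{1/2}\Big(\frac QN\Big)^{\Re w}\Big(1+\Big(\frac NQ\Big)^{1/2}\Big).$$
The sum over $Q$ and $|f|\le Y$ is $\ll YX^{1/2+O(\delta)}N^{1/2}$.

**Treatment of the residues at $a+w=1$ and $b+w=1$.** Consider the first. There $s=1-w-\alpha$, and the power of $X$ is $X^{1+(\beta-\alpha)/2}$, independently of $w$. We only need to show that the sum over $f$ can be completed.

The definition of $G_k$ gives
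$$\sum_{k=\square}|k|^{w-1}\frac{G_k(m)}{|m|^{1/2}}=\zeta_S(2-2w)\,g_w(m),$$
where $g_w$ is multiplicative and, for $j\ge1$,
$$g_w(p^j)=\begin{cases}(1-q^{2w-2})\,q^{(j-1)(w-1/2)}&\text{if $j$ is odd},\\ (1-q^{-1})\,q^{j(w-1/2)}&\text{if $j$ is even}.\end{cases}$$
The residue of (5.4) is therefore
$$r_S\,\zeta_S(1+\beta-\alpha)\,c_{1,1}(w)\,\zeta_S(2-2w)\sum_{(l,f)=1}b_l|l|^{-w}\Pi_{f,l}(w).$$
Here $\Pi_{f,l}$ is the Euler product of $\zeta_S(x)^{-1}\zeta_S(y)^{-1}\sum_{(n,f)=1}\tau_{x,y}(n)g_w(nl)$, evaluated at $x=1$, $y=1+\beta-\alpha$.

For $-\delta\le\Re w\le1-5\delta$, its factors at $p\nmid fl$ are $1+O(q^{-1-4\delta})$. On the line $\Re w=1-5\delta$, with $l=l_0l_1^2$ as in (4.1), the other factors give
$$|l|^{-w}\Pi_{f,l}(w)\ll|fl|^\varepsilon|l_0|^{-1+5\delta}|l_1|^{-1}.$$
We move $w$ to that line. The pole at $w=\frac12$ is cancelled by $H(\frac12-\alpha)=0$, and $\Re s$ stays positive. The sum over $f$ now converges absolutely, and completing it costs $X^{1+O(\delta)}/Y$. The second residue is treated in the same way.

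**End of the proof of Proposition 4.1.** Add the corresponding terms for $I(-\alpha,-\beta;d)$. After division by $X$, all errors are $\ll X^{-(1-\theta)/8+O(\delta)}$. So, for small $\delta$,
$$\mathbb E[\mathcal B\lambda(\alpha)\lambda(\beta)]=\sum_lb_l\Big(T(\alpha,\beta;l)+T(-\alpha,-\beta;l)+\sum_\pm C_\pm(\alpha,\beta;l)X^{\pm\frac{\alpha-\beta}2}\Big)+O(X^{-2\nu}),$$
where the numbers $C_\pm$ depend neither on $X$ nor on the sequence $(b_l)$.

We identify them by symmetry, as is done for residues of multiple Dirichlet series [DGH]. Take $\mathcal B$ to consist of one fixed term and let $X\to\infty$. The left-hand side is unchanged by $\beta\mapsto-\beta$. Subtracting the two resulting formulas, we find that a fixed linear combination of the four powers $X^{(\pm\alpha\pm\beta)/2}$ is $O(X^{-2\nu})$. The exponents are distinct and have real part greater than $-2\nu$, so every coefficient vanishes. Hence
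$$C_\pm(\alpha,\beta;l)X^{\pm(\alpha-\beta)/2}=T(\pm\alpha,\mp\beta;l).\qquad∎$$

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** Choose a rational prime $\ell\equiv1\pmod{2n}$ unramified in $K_0$. Let $K$ be the compositum of $K_0$ with the subfield of degree $n$ of the $\ell$-th cyclotomic field. Then $K/K_0$ is cyclic of degree $n$, and its infinite places split.

We use cyclic automorphic induction ([AC, Chapter 3, §6], [He]). It attaches to a Hecke character $\chi$ of $K$ an automorphic representation $\pi$ of $GL_n(\mathbb A_{K_0})$, compatibly with local induction. Thus $\Lambda(s,\pi)=\Lambda(s,\chi)$, and the conductor of $\pi$ is $\mathfrak d_{K/K_0}N_{K/K_0}\mathfrak f(\chi)$. The representation $\pi$ determines $\chi$ up to Galois conjugacy. It is cuspidal if no non-trivial element of $\mathrm{Gal}(K/K_0)$ fixes $\chi$. If $\chi$ is quadratic, then $\pi$ is self-dual by strong multiplicity one.

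Suppose that a non-trivial automorphism fixes $\chi\in\mathcal F_K(X)$. Away from the primes ramified in $K/K_0$, the conductor of $\chi$ is then extended from a proper subfield of $K$. There are $O(X^{1/2})$ such conductors, and each belongs to $O(1)$ quadratic characters. After discarding these, Theorem A still provides $\gg X$ characters without zeros in $\mathcal T$. Rescaling $X$ by a constant finishes the proof. ∎

**Proof of Theorem C.** Call a number field *good* if its zeta function has no zero in $\mathcal T$. The field $\mathbb Q$ is good, since the non-trivial zeros of $\zeta$ satisfy $|\Im s|>14$.

If $E/K$ is the quadratic extension attached to $\chi$, then $\zeta_E(s)=\zeta_K(s)L(s,\chi)$ and $|D_E|=D_K^2N\mathfrak f(\chi)$. By Theorem A, a good field $K$ has $\gg_KX$ good quadratic extensions with $|D_E|\le X$. Each isomorphism class of fields occurs a bounded number of times among them. Induction gives both the count and the tower.

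Finally, Lemma 2.2 applied to $s(s-1)\Lambda_E(s)$, where $\Lambda_E$ is the completed zeta function, shows that $\zeta_E<0$ on $(0,1)$ for every good $E$. ∎

## Appendix A. Zeros away from the critical point

**Lemma A.1.** *Fix $0<\eta<\frac12$. The probability that $L(s,d)$ has a zero with $\Re s\ge\frac12+\eta$ and $|\Im s|\le1$ is $O_\eta(X^{-\eta/10})$.*

**Proof of Lemma A.1.** Put $M_0(s,d):=\sum_{|m|\le X^{1/4}}\mu(m)\psi_d(m)|m|^{-s}$ and $y:=X^{1/8}$. The Dirichlet coefficients of $LM_0$ vanish for $1<|n|\le X^{1/4}$. If $\rho$ is a zero as in the statement, then $\Re\rho<1$ and
$$\frac1{2\pi i}\int_{(2)}(LM_0)(\rho+w,d)\,\Gamma(w)y^w\,dw=1+O(1/y).$$
Move the line to $\Re w=\frac12-\Re\rho$. The pole at $w=0$ is cancelled by the zero, so
$$1\ll_\eta y^{-\eta}\int_{\mathbb R}|(LM_0)(\tfrac12+it,d)|\,e^{-|t|}\,dt.$$
By Lemma 2.1 and Hölder's inequality, the average of the last integral is $\ll X^\varepsilon$. ∎

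## Appendix B. The computation of a numerical series

**Proof of Lemma 3.1.** Let $\varphi(z):=\sinh(z)/z=\prod_{i\ge1}(1+z^2/(\pi^2i^2))$. Then
$$F(z)=\theta\Big(1+\frac\theta2\Big)\,\varphi\Big(\Big(1+\frac\theta2\Big)z\Big)\,\varphi\Big(\frac{\theta z}2\Big).$$
For $z\in\mathcal C$ and $t\ge0$ we have $|1+tz^2|^2\ge1+t^2|z|^4$, with equality on the boundary of $\mathcal C$. Hence $|F(z)|\ge F(0)\ge\frac12$. Since $1+\frac\theta2\ge\frac{3\theta}2$, we also have
$$|F(z)|\ge\theta^2\,|F_1(\theta|z|e^{i\pi/4})|,\qquad F_1(z):=\frac{\cosh2z-\cosh z}{z^2}.$$

On the ray $\arg z=\pi/4$ we have $\bar z=-iz$. The product formula for $\cosh$ then gives
$$|\cosh2z-\cosh z|^2=\sum_{j\ge1}\frac{E_j|z|^{4j}}{(4j)!},\qquad E_j:=64^j+4^j-2\Re\big((7+24i)^j\big).$$
Note that $E_j\ge64^j-2\cdot25^j>0$. We may therefore take $w_j:=\theta^{4j+4}E_{j+1}/(4j+4)!$. The series in the lemma becomes
$$\sum_{j\ge0}\theta^{-4j-3}t_j,\qquad t_j:=\frac{4j+4}{E_{j+1}}\binom{4j+2}{2j+1}.$$
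Its first four coefficients are
$$t_0=\frac8{54},\qquad t_1=\frac{160}{5166},\qquad t_2=\frac{3024}{285714},\qquad t_3=\frac{54912}{16447806},$$
and their sum is less than $0.1931$.

For $j\ge4$ we have $\binom{4j+2}{2j+1}\le16^j$ and $E_{j+1}\ge0.98\cdot64^{j+1}$. Thus $t_j\le(j+1)4^{-j}/15.68$. As $\sum_{j\ge4}(j+1)4^{-j}=\frac1{36}$, these terms add up to less than $0.0018$.

Hence $\sum_jt_j<0.1949$. The series is continuous at $\theta=1$, so it is less than $0.195$ for $\theta<1$ close enough to $1$. ∎
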